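\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\rk}{\operatorname{rk}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{Maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Que}[Thm]{Question}
\theoremstyle{remark}
\newtheorem*{Not}{Notation}

\title[The class-breadth conjecture for odd primes]{Counterexamples to the class-breadth conjecture for odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The class-breadth conjecture states that a finite $p$-group whose largest conjugacy class has $p^b$ elements has nilpotency class at most $b+1$. Counterexamples were known only for $p=2$. We show that the conjecture is false for every prime $p$, and that the class can exceed the breadth by an arbitrarily large amount.
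\end{abstract}

\section{Introduction}

Fix a prime $p$ and a finite $p$-group $G$. If the largest conjugacy class of $G$ has $p^b$ elements, then $b=b(G)$ is called the breadth of $G$. In 1969, C. R. Leedham-Green, P. M. Neumann and J. Wiegold studied the conjecture that the nilpotency class $c=c(G)$ always satisfies
\[
c\leq b+1,
\]
now known as the class-breadth conjecture (see \cite{LNW}). They proved it for metabelian groups and for groups that are not covered by their two-step centralizers, and they showed that $c\leq \frac{p}{p-1}b+1$ in general. M. Cartwright later obtained the bound $c\leq \frac53 b+1$ in \cite{Cartwright}.

For $p=2$ the conjecture is false. W. Felsch, J. Neub\"user and W. Plesken used space groups to construct $2$-groups with $c-b$ arbitrarily large \cite{FNP}, and B. Eick, M. F. Newman and E. A. O'Brien found a counterexample of order $2^{19}$ \cite{ENO}. The latter paper also shows that the analogous statement for Lie algebras fails over every finite field. On the other hand, it verifies the conjecture for the uniserial $3$-adic space groups of dimension at most $54$.

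For groups of odd order the conjecture has remained open. We refer to the recent preprint of A. Skutin \cite{Skutin} for this case and for the partial results, which include the groups of breadth at most $p+1$ and the groups of maximal class. In this note we disprove the conjecture for all odd primes.

\begin{Maintheorem}
Let $p$ be any prime number.
\begin{itemize}
\item[(a)] For every positive integer $\ell$ there are infinitely many $3$-generated finite $p$-groups $G$, of derived length at most $3$ and of $(p,\ell)$-bounded rank, such that $c(G)\geq b(G)+\ell$.
\item[(b)] There are finite $p$-groups of arbitrarily large class $c$ whose breadth $b$ satisfies
\[
c-b\geq \frac14\sqrt{\frac{c}{p^3\log_p c}}\,.
\]
\end{itemize}
\end{Maintheorem}

In particular, the theorem of \cite{LNW} on metabelian groups does not extend to derived length $3$ for any prime. The groups are explicit. For instance, for each $p\geq5$ we obtain a group of class $p^5$ and breadth at most $p^5-p+2$. The construction also works for $p=2$, but we claim novelty only for odd $p$.

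The first ingredient of the proof resembles a construction of A. D\'iaz Ramos, O. Garaialde Oca\~na and J. Gonz\'alez-S\'anchez \cite[Section 3]{DGG}. They write a finite nilpotent Lie algebra as a quotient of lattices, and rescale the lower central filtration until every commutator is divisible by $p$. The price is a kernel and an index, and both are small because their rank and exponent are under control. We make a similar exchange, with a uniformizer $\pi$ in the place of $p$. We arrange that one power of $\pi$ is worth $q=p^s$ steps of the lower central series. A subgroup $N$ whose commutators are all divisible by $\pi$ then saves $q$ in breadth, while its index costs only $s+1$. The Lazard correspondence used in \cite{DGG} is not available in large class, so we rescale directly in the group. The device for this is a twisted wreath product, familiar from uniserial space groups \cite{LGM} and from the inflation of Lie algebras of maximal class \cite{CMN}.

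The second ingredient deals with the elements outside $N$. We use a wildly ramified automorphism of order $p$ together with a group of units of norm one. As in Hilbert's Theorem 90, this forces every element outside $N$ to have many fixed points. A count by rank and exponent shows that these fixed points outweigh the order of the acting group.

\begin{Not}
All logarithms are to the base $p$. For $g\in G$ we put $b_G(g)=\log|G:C_G(g)|$, so that $b(G)$ is the maximum of the numbers $b_G(g)$. The terms of the lower central series are $\gamma_i(G)$, and $\rk(G)$ is the least $r$ such that every subgroup of $G$ is $r$-generated. If a group $H$ acts on an additive abelian group $A$, then $[A,H]$ is the subgroup generated by the elements $(h-1)a$. We set $[A,{}_0H]=A$ and $[A,{}_{i+1}H]=[[A,{}_iH],H]$, and we write $C_A(h)$ for the subgroup of fixed points of $h$. A quantity is $(p,\ell)$-bounded if it has an upper bound depending only on $p$ and $\ell$.
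\end{Not}

\section{Preliminaries}

\subsection{Class and breadth of split extensions}
We collect three elementary facts.

\begin{Lem}\label{lem:basic}
Let $G=A\rtimes H$ be a finite $p$-group with $A$ abelian.
\begin{itemize}
\item[(a)] If $N\leq G$ and $g\in N$, then $b_G(g)\leq \log|G:N|+\log|[N,N]|$.
\item[(b)] If $g=ah$ with $a\in A$ and $h\in H$, then $b_G(g)\leq\log|G|-\log|C_A(h)|$.
\item[(c)] For all $i\geq0$ we have $\gamma_{i+1}(G)=[A,{}_iH]\,\gamma_{i+1}(H)$.
\end{itemize}
\end{Lem}

\begin{proof}
The $N$-conjugacy class of $g$ lies in the coset $g[N,N]$, and $|G:C_G(g)|\leq|G:N|\,|N:C_N(g)|$. This gives (a). Since $A$ is abelian, $C_A(h)$ centralizes $ah$, which gives (b).

For (c), put $K_i=[A,{}_iH]\,\gamma_{i+1}(H)$. Clearly $K_0=G$ and $K_i\leq\gamma_{i+1}(G)$. The three subgroups lemma yields $[A,\gamma_i(H)]\leq[A,{}_iH]$. Hence each $K_i$ is normal in $G$ and $[K_{i-1},G]\leq K_i$. The reverse inclusion follows by induction.
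\end{proof}

\subsection{Valuation rings with an automorphism of order $p$}
Our groups are built from the following data.

\begin{Defi}\label{defi:triple}
A \emph{wild triple} $(R,\pi,\sigma)$ consists of a discrete valuation ring $R$ with residue field $\F_p$, a uniformizer $\pi$, and an automorphism $\sigma$ of $R$ of order $p$, such that the unit
\[
u=\sigma(\pi)/\pi
\]
satisfies $v(u-1)=1$. Here $v$ is the valuation with $v(\pi)=1$. We write $e=v(p)$, so that $e=\infty$ in characteristic $p$.
\end{Defi}

\begin{Ex}\label{ex:charp}
Let $R=\F_p[[t]]$, $\pi=t$ and $\sigma(t)=t/(1+t)$. Then $\sigma^i(t)=t/(1+it)$ and $u=(1+t)^{-1}$, so this is a wild triple.
\end{Ex}

This example is enough to disprove the conjecture. To obtain infinite families of bounded rank we lift it to characteristic zero, by means of the standard deformation of an Artin--Schreier automorphism to a Kummer automorphism (compare \cite{OSS}).

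\begin{Lem}\label{lem:lift}
For every $j\geq1$ there is a wild triple with $e=(p-1)p^j$.
\end{Lem}

\begin{proof}
Let $\zeta$ be a primitive $p$-th root of unity. The ring $S=\Z_p[\zeta][[t]]$ is regular local of dimension $2$, with maximal ideal $\mathfrak m=(\zeta-1,t)$. Let $\sigma$ be its $\Z_p[\zeta]$-automorphism with $\sigma(t)=\zeta t/(1+t)$. By induction,
\[
\sigma^i(t)=\frac{\zeta^it}{1+(1+\zeta+\dots+\zeta^{i-1})t},
\]
and so $\sigma^p=1$. The element $w=\prod_{i=0}^{p-1}\sigma^i(t)$ is fixed by $\sigma$ and is a unit multiple of $t^p$. Therefore $\sigma$ acts on
\[
R=S/(\zeta-1-w^{p^{j-1}}).
\]
The element we divide by lies in $\mathfrak m\setminus\mathfrak m^2$. Thus $R$ is a discrete valuation ring with residue field $\F_p$, and the image $\pi$ of $t$ is a uniformizer. In $R$ we have $v(\zeta-1)=p^j$, whence $v(p)=(p-1)p^j$. Since $p^j\geq2$,
\[
u=\zeta(1+\pi)^{-1}\equiv1-\pi \pmod{\pi^2}.
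\]
In particular $\sigma$ acts nontrivially on $R$, and so it has order $p$.
\end{proof}

Given a wild triple, let $U$ be the subgroup of $1+\pi R$ generated by $u,\sigma(u),\dots,\sigma^{p-1}(u)$. It is invariant under $\sigma$.

\begin{Lem}\label{lem:units}
Let $(R,\pi,\sigma)$ be a wild triple.
\begin{itemize}
\item[(a)] Every $y\in U$ satisfies $y\,\sigma(y)\cdots\sigma^{p-1}(y)=1$, and $U$ can be generated by $p-1$ elements.
\item[(b)] If $y\in1+\pi R$ and $i\geq0$, then $v(y^{p^i}-1)\geq\min\{p^i,e\}$.
\item[(c)] If $e<\infty$ and $v(y-1)\geq e$, then $v(y^p-1)\geq v(y-1)+e$.
\end{itemize}
\end{Lem}

\begin{proof}
The product $u\,\sigma(u)\cdots\sigma^{p-1}(u)$ telescopes to $\sigma^p(\pi)/\pi=1$, which implies both statements in (a). For $x\in R$ we have $(1+x)^p-1-x^p\in pxR$, and hence
\[
v\big((1+x)^p-1\big)\geq\min\{p\,v(x),\;v(x)+e\}.
\]
This gives (c) at once, and (b) by induction on $i$.
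\end{proof}

\section{Rescaled lattices}\label{sec:rescale}

Throughout this section and the next, we fix a wild triple $(R,\pi,\sigma)$ and an integer $s\geq1$, and we put $q=p^s$. Let $\widehat R$ be the direct product of $q$ copies of the ring $R$, with $R$ embedded diagonally. Consider the ring automorphism
\[
\kappa(x_0,x_1,\dots,x_{q-1})=(\sigma(x_{q-1}),x_0,\dots,x_{q-2}).
\]
Then $\kappa^q$ acts as $\sigma$ on every coordinate, so $\kappa$ has order $pq$. It preserves the ideals $\pi^i\widehat R$ and the group of units
\[
\widehat U=U\times\dots\times U\subseteq 1+\pi\widehat R.
\]
The group $\widehat H=\widehat U\rtimes\langle\kappa\rangle$ acts on the additive group of $\widehat R$ by
\[
(\lambda\kappa^i)x=\lambda\,\kappa^i(x).
\]

For $n\geq1$, let $A_n$ be the additive group of $\widehat R/\pi^n\widehat R$, and let $\Lambda_n$ be the image of $\widehat U$ in the group of units of this quotient ring. We define the finite $p$-groups
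\[
H_n=\Lambda_n\rtimes\langle\kappa\rangle,\qquad G_n=A_n\rtimes H_n,\qquad N_n=A_n\rtimes\Lambda_n,
\]
where $\langle\kappa\rangle$ is still cyclic of order $pq$. Note that $|A_n|=p^{qn}$ and that $G_n$ has derived length at most $3$.

We first record that commutators in $N_n$ are divisible by $\pi$.

\begin{Lem}\label{lem:powerful}
The subgroup $N_n$ has index $p^{s+1}$ in $G_n$, and $[N_n,N_n]\leq\pi A_n$. In particular, $|[N_n,N_n]|\leq p^{qn-q}$.
\end{Lem}

\begin{proof}
The quotient $G_n/N_n$ is isomorphic to $\langle\kappa\rangle$. Since $\widehat U\subseteq1+\pi\widehat R$, the abelian group $\Lambda_n$ acts trivially on $A_n/\pi A_n$. Hence $N_n/\pi A_n$ is abelian.
\end{proof}

For the whole group $H_n$, on the other hand, it takes $q$ commutators to gain one power of $\pi$. Put
\[
\varepsilon=(1,0,\dots,0)\in\widehat R,\qquad \mu=(u,1,\dots,1)\in\widehat U.
\]

\begin{Prop}\label{prop:uniserial}
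We have $[A_n,{}_{qn-1}H_n]\neq0$ and $[A_n,{}_{qn}H_n]=0$. Moreover, $G_n$ is generated by the images of $\varepsilon$, $\mu$ and $\kappa$.
\end{Prop}

\begin{proof}
The automorphism $\sigma$ acts trivially on each group $\pi^iR/\pi^{i+1}R$, as this group has order $p$. So $\kappa$ acts on $\pi^i\widehat R/\pi^{i+1}\widehat R\cong\F_p^{\,q}$ as the cyclic shift of the coordinates. In $\F_p[X]$ we have $(X-1)^{q-1}=1+X+\dots+X^{q-1}$. Therefore, if $a\in R$ has valuation $i$ and $x\equiv a\varepsilon\pmod{\pi^{i+1}\widehat R}$, then
\begin{equation}\label{eq:shift}
(\kappa-1)^{q-1}x\equiv(a,a,\dots,a)\pmod{\pi^{i+1}\widehat R}.
\end{equation}
The operator $\mu-1$ is multiplication by $(u-1)\varepsilon$, and $v(u-1)=1$. Setting $\theta=(\mu-1)(\kappa-1)^{q-1}$, we obtain
\[
\theta x\equiv(u-1)a\,\varepsilon\pmod{\pi^{i+2}\widehat R}.
\]
By induction, $\theta^i\varepsilon\equiv(u-1)^i\varepsilon\pmod{\pi^{i+1}\widehat R}$ for all $i\geq0$. One more application of \eqref{eq:shift} shows that
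\[
(\kappa-1)^{q-1}\theta^{\,n-1}\varepsilon\notin\pi^n\widehat R.
\]
The operator on the left is a product of $(q-1)+q(n-1)=qn-1$ factors of the form $h-1$ with $h\in\widehat H$. Hence the $H_n$-submodule $B$ of $A_n$ generated by $\varepsilon$ satisfies $[B,{}_{qn-1}H_n]\neq0$.

Since $H_n$ and $A_n$ are $p$-groups, the series $[B,{}_iH_n]$ decreases strictly until it reaches $0$. As $|A_n|=p^{qn}$, it follows that $B=A_n$ and $[A_n,{}_{qn}H_n]=0$.

Finally, the conjugates of $\mu$ under $\langle\kappa\rangle$ are the tuples with one coordinate equal to some $\sigma^i(u)$ and all other coordinates equal to $1$. These generate $\widehat U$, so $\mu$ and $\kappa$ generate $H_n$. Together with $B=A_n$, this proves the last statement.
\end{proof}

We now turn to the elements outside $N_n$. This is where the norm condition on $U$ is used.

\begin{Prop}\label{prop:fixed}
Suppose that $p$ divides $n$. Then every $h\in H_n\setminus\Lambda_n$ satisfies $|C_{A_n}(h)|\geq p^{n/p}$.
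\end{Prop}

\begin{proof}
Lift $h$ to an element $\lambda\tau\in\widehat H$, again denoted by $h$, where $\lambda\in\widehat U$ and $\tau\in\langle\kappa\rangle$ has order $d>1$. Then
\[
h^i=\lambda_i\tau^i,\qquad\text{where }\lambda_i=\lambda\,\tau(\lambda)\cdots\tau^{i-1}(\lambda).
\]
The group $\langle\tau\rangle$ contains the unique subgroup of order $p$ of $\langle\kappa\rangle$, namely $\langle\kappa^q\rangle$, and $\kappa^q$ acts as $\sigma$ on each coordinate. Splitting $\langle\tau\rangle$ into cosets of $\langle\kappa^q\rangle$ and applying Lemma \ref{lem:units}(a), we find that $\lambda_d=1$. Thus $h^d=1$, and for every $y\in\widehat R$ the element
\[
x=\sum_{i=0}^{d-1}h^iy=\sum_{i=0}^{d-1}\lambda_i\,\tau^i(y)
\]
is fixed by $h$.

We claim that $x\neq0$ for some $y$. As $l$ runs from $0$ to $pq-1$, the map that sends $y$ to the $0$-th coordinate of $\kappa^l(y)$ runs through the $pq$ distinct ring homomorphisms
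\[
\widehat R\to R,\qquad y\mapsto\sigma^a(y_b)\qquad(0\leq a<p,\ 0\leq b<q).
\]
By Dedekind's lemma, these are linearly independent over the field of fractions of $R$. The $0$-th coordinate of $x$ is a linear combination of $d$ of them with unit coefficients, so the claim holds.

Let $w=\prod_{i=0}^{p-1}\sigma^i(\pi)$. This element has valuation $p$ and is fixed by $\sigma$, so multiplication by $w$ is injective on $\widehat R$ and commutes with $h$. After dividing $x$ by a suitable power of $w$, we may assume that $x$ is fixed by $h$ and has a coordinate of valuation at most $p-1$. The $p^{n/p}$ elements
\[
\sum_{i=0}^{n/p-1}c_i\,w^ix,\qquad c_i\in\{0,1,\dots,p-1\},
\]
are then fixed by $h$. In the chosen coordinate, the difference of any two of them has valuation at most $p(n/p-1)+(p-1)=n-1$. Hence their images in $A_n$ are distinct.
\end{proof}

\section{Counting arguments}

It remains to compare the fixed points just found with the order of $H_n$. The point is that the rank of $\Lambda_n$ is bounded independently of $n$, while its exponent grows slowly.

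\begin{Lem}\label{lem:order}
Let $m\geq0$ be such that $y^{p^m}\equiv1\pmod{\pi^n}$ for all $y\in U$. Then
\[
\log|H_n|\leq q(p-1)m+s+1.
\]
If $e<\infty$, then also $\rk(G_n)\leq q(e+p-1)+1$.
\end{Lem}

\begin{proof}
By Lemma \ref{lem:units}(a), the abelian group $\Lambda_n$ can be generated by $q(p-1)$ elements. Its exponent divides $p^m$, and $|H_n:\Lambda_n|=p^{s+1}$. This gives the first bound. If $e<\infty$, then $|A_n:pA_n|\leq p^{qe}$, so $\rk(A_n)\leq qe$. The second bound follows because rank is subadditive in extensions.
\end{proof}

\begin{Thm}\label{thm:count}
Let $m$ be as in Lemma \ref{lem:order}. Suppose that $p$ divides $n$ and that
\begin{equation}\label{eq:condition}
\frac np\geq q\big((p-1)m+1\big).
\end{equation}
Then
\[
c(G_n)=qn\qquad\text{and}\qquad b(G_n)\leq qn-(q-s-1).
\]
\end{Thm}

\begin{proof}
Since $s+1\leq q$, Lemma \ref{lem:order} and \eqref{eq:condition} give
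\[
c(H_n)\leq\log|H_n|\leq n/p<qn.
\]
By Lemma \ref{lem:basic}(c) and Proposition \ref{prop:uniserial}, we conclude that $\gamma_{qn}(G_n)\neq1$ and $\gamma_{qn+1}(G_n)=1$.

Now let $g\in G_n$. If $g\in N_n$, then Lemma \ref{lem:basic}(a) and Lemma \ref{lem:powerful} give
\[
b_{G_n}(g)\leq(s+1)+(qn-q).
\]
If $g\notin N_n$, write $g=ah$ with $a\in A_n$ and $h\in H_n\setminus\Lambda_n$. By Lemma \ref{lem:basic}(b), Proposition \ref{prop:fixed} and Lemma \ref{lem:order},
\[
b_{G_n}(g)\leq qn+q(p-1)m+s+1-\frac np.
\]
By \eqref{eq:condition}, the right-hand side is at most $qn-q+s+1$.
\end{proof}

\begin{Ex}\label{ex:explicit}
Take the wild triple of Example \ref{ex:charp} and $n=p^m$. By Lemma \ref{lem:units}(b), this $m$ satisfies the hypothesis of Lemma \ref{lem:order}. Condition \eqref{eq:condition} becomes $p^{m-1}\geq q((p-1)m+1)$.
\begin{itemize}
\item[(a)] For $p\geq5$, choose $q=p$ and $m=4$. The condition reads $p^2\geq4p-3$, which holds. We obtain a $p$-group of class $p^5$ and breadth at most $p^5-p+2$.
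\item[(b)] For $p=3$, choose $q=9$ and $m=6$. The condition reads $243\geq117$. We obtain a $3$-group of class $6561$ and breadth at most $6555$.
\end{itemize}
Thus the class-breadth conjecture is false for every odd prime.
\end{Ex}

\section{Main result and further work}

We now choose the parameters so that Theorem \ref{thm:count} applies to infinitely many $n$ at once, and we deduce the Main Theorem.

\begin{Thm}\label{thm:main}
Let $p$ be a prime number and let $s\geq1$. There is a sequence $P_1,P_2,\dots$ of $3$-generated finite $p$-groups, of derived length at most $3$ and of $(p,s)$-bounded rank, such that for all $k\geq1$
\[
c(P_k)-b(P_k)\geq p^s-s-1\qquad\text{and}\qquad c(P_k)=k\,c(P_1).
\]
Moreover, $p^s\leq c(P_1)<(2s+5)\,p^{2s+3}$.
\end{Thm}

\begin{proof}
Put $q=p^s$, and let $j$ be the least positive integer such that
\[
p^{j-1}\geq q(j+2).
\]
This inequality fails for $j=1$. It holds for $j=2s+4$, because $p^{s+3}\geq2s+6$. Hence $2\leq j\leq2s+4$, and by minimality
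\begin{equation}\label{eq:minimal}
p^{j-2}<q(j+1)\leq q(2s+5).
\end{equation}
By Lemma \ref{lem:lift} there is a wild triple with $e=(p-1)p^j$. For $k\geq1$, let $n=ek$ and let $P_k$ be the group $G_n$ of Section \ref{sec:rescale}. It has derived length at most $3$, and it is $3$-generated by Proposition \ref{prop:uniserial}. Its rank is $(p,s)$-bounded by Lemma \ref{lem:order}.

Let $y\in U$. Since $p^{j+1}\geq e$, Lemma \ref{lem:units}(b) gives $v(y^{p^{j+1}}-1)\geq e$. Applying Lemma \ref{lem:units}(c) a further $k-1$ times, we get $v(y^{p^{j+k}}-1)\geq ek$. So we may take $m=j+k$ in Lemma \ref{lem:order}. Now $p$ divides $n$ and $(j+2)k\geq j+k+1$. Therefore
\[
\frac np=(p-1)p^{j-1}k\geq q(p-1)(j+2)k\geq q(p-1)(m+1),
\]
which implies \eqref{eq:condition}. Theorem \ref{thm:count} gives $c(P_k)=qek$ and $c(P_k)-b(P_k)\geq q-s-1$. Finally, \eqref{eq:minimal} yields
\[
q\leq c(P_1)=qe<qp^{j+1}<(2s+5)\,p^3q^2.\qedhere
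\]
\end{proof}

\begin{proof}[Proof of the Main Theorem]
For (a), take the least $s$ with $p^s-s-1\geq\ell$. The groups $P_k$ have the required properties, and they are pairwise non-isomorphic because their classes differ.

For (b), let $s\geq3$, and write $c$ and $b$ for the class and breadth of $P_1$. Then $c\geq p^s$, so $c$ tends to infinity with $s$, and $2s+5\leq4s\leq4\log c$. Theorem \ref{thm:main} gives $c<4p^{2s+3}\log c$. Since $s+1\leq p^s/2$, we conclude that
\[
c-b\geq\frac{p^s}{2}>\frac14\sqrt{\frac{c}{p^3\log c}}\,.\qedhere
\]
\end{proof}

We have not determined how large $c-b$ can be. In our construction the elements of $N_n$ save about $q$ in breadth, the remaining elements are only guaranteed to save about $n/p$, and the class is $qn$. These estimates therefore cannot give a gap larger than a multiple of $\sqrt c$, whereas the known upper bounds on $c-b$ are linear in $b$.

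\begin{Que}
Fix a prime $p$. Do finite $p$-groups satisfy $c\leq(1+o(1))\,b$ as $b$ tends to infinity?
\end{Que}

In Theorem \ref{thm:main}, the gap we obtain does not grow along each family of bounded rank. A group of bounded rank has a powerful $p$-central subgroup of bounded index \cite{Symonds}, and this suggests the following weaker form of the conjecture.

\begin{Que}
Is there a function $f$ such that every finite $p$-group of rank $r$ satisfies $c\leq b+f(p,r)$?
\end{Que}

Our examples also do not decide whether the conjecture holds, for odd $p$, for the uniserial $p$-adic space groups considered in \cite{ENO}.

\end{document}
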